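\documentclass[12pt,reqno,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\Ball}{\mathbf{B}}
\newcommand{\meas}{\operatorname{meas}}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}

\title[Mahler's problem for almost every base]{Double roots, self-affine measures, and Mahler's problem for almost every base}
\author{Claude}
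\date{Autonomous unpublished manuscript}

\begin{abstract}
Mahler asked whether there is a $\xi>0$ such that the fractional parts of $\xi(3/2)^n$ are all less than $1/2$. We study this question for Lebesgue almost every base $\alpha$, allowing $\xi$ to depend on $\alpha$. We prove that there is no such $\xi$ for almost every $\alpha\in(1,1.58]$, and that there is one for almost every $\alpha>\pi^2/4$. For large bases we settle the problem for arcs of arbitrary length: for almost every $\alpha$ above an absolute constant, the critical length of an arc containing a whole sequence $\xi\alpha^n$ modulo one is exactly $1/\alpha$. The proofs rest on a bound for the number of integer polynomials whose value and derivative at $\alpha$ are approximately prescribed. It extends a theorem of Shmerkin on self-similar measures to self-affine measures whose linear part is a Jordan block.
\end{abstract}
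\maketitle

\tableofcontents

\section{Introduction}

By classical theorems of Weyl and Koksma, a geometric progression $\xi\alpha^n$ with $\alpha>1$ and $\xi\ne0$ is almost surely uniformly distributed modulo one if either parameter is fixed and the other is chosen at random. Much less is known about assertions that are to hold for \emph{every} $\xi$. The best known question of this kind was raised by Mahler \cite{Ma} in 1968. Call $\xi>0$ a \emph{$Z_\alpha$-number} if $\{\xi\alpha^n\}<1/2$ for all $n\ge0$. Mahler asked whether $Z_{3/2}$-numbers exist, and it is conjectured that they do not. Flatto, Lagarias and Pollington \cite{FLP} proved that, for coprime $p>q\ge2$, no interval of length less than $1/p$ contains all the numbers $\{\xi(p/q)^n\}$. Dubickas extended this to algebraic bases \cite{D1}, and found algebraic bases in $(1,2)$ both with and without $Z_\alpha$-numbers \cite{D2}. The subject is surveyed in \cite{Bu}.

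Let $\omega(\alpha)$ be the infimum of the lengths of the arcs of $\R/\Z$ that contain a whole sequence $(\xi\alpha^n)_{n\ge0}$ with $\xi\ne0$. At each step an interval of values is stretched by the factor $\alpha$, and an arc of length $\ell$ should retain a proportion $\ell$ of it. The usual heuristic therefore predicts that $\omega(\alpha)=1/\alpha$, and that $Z_\alpha$-numbers appear at $\alpha=2$. For integer bases and irrational $\xi$ the critical length is indeed $1/\alpha$, by a theorem of Bugeaud and Dubickas \cite{BD}. Since $\omega$ vanishes at Pisot numbers, the prediction cannot hold for all $\alpha$, and the natural problem is to prove it for almost all $\alpha$. The best almost everywhere bounds known to us are
\begin{equation}\label{old}
\frac{\lfloor\alpha\rfloor}{(1+\alpha)^2}\le\omega(\alpha)\le\frac1{\alpha-1}.
\end{equation}
The upper bound, which holds for every $\alpha>2$, is due to Tijdeman \cite{Ti}. The lower bound is what one gets from the counting argument of Pisot \cite{Pi}, Erd\H{o}s \cite{Er} and Kahane \cite{Ka}. It never exceeds $1/4$, so it does not exclude $Z_\alpha$-numbers for any base.

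In this paper we prove the predicted formula for almost every sufficiently large base, and the analogue of Mahler's conjecture for almost every base in an interval containing $3/2$. We do so by relating the problem to the work of Hochman \cite{Ho} and Shmerkin \cite{Sh} on fractal measures with overlaps.

\section{Main results}\label{main}

By an \emph{$\alpha$-orbit} we mean a sequence $(\xi\alpha^n)_{n\ge0}$ in $\T=\R/\Z$ with $\xi\ne0$. A tail of an $\alpha$-orbit is again an $\alpha$-orbit. The words `almost every' always refer to Lebesgue measure.

\begin{theorem}\label{large}
There is an absolute constant $\alpha_0$ such that $\omega(\alpha)=1/\alpha$ for almost every $\alpha\ge\alpha_0$. More precisely, for almost every $\alpha\ge\alpha_0$, every arc of length greater than $1/\alpha$ contains an $\alpha$-orbit, and no arc of length less than $1/\alpha$ does.
\end{theorem}

The next theorem concerns Mahler's original interval. Its second part should be compared with the range $\alpha>3$ given by \eqref{old}.

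\begin{theorem}\label{Z}
{\rm(i)} For almost every $\alpha\in(1,1.58]$ we have $\omega(\alpha)>1/2$. In particular, there is no $Z_\alpha$-number.

{\rm(ii)} For almost every $\alpha>\pi^2/4=2.467\ldots$ there is a $Z_\alpha$-number.
\end{theorem}

Applying part (i) to $\xi/2$ we obtain the following.

\begin{corollary}
For almost every $\alpha\in(1,1.58]$ and for every $\xi\ne0$, the sequence $\lfloor\xi\alpha^n\rfloor$ has infinitely many even terms and infinitely many odd terms.
\end{corollary}

As the base tends to $1$, all orbits become nearly dense.

\begin{theorem}\label{small}
For almost every $\alpha>1$ we have $\omega(\alpha)\ge1-2(\alpha-1)^{1/3}$.
\end{theorem}

All three theorems depend on a counting result. The terms used in it are defined in Section \ref{prelim}, where we also show that almost every $\alpha$ is separated.

\begin{theorem}\label{count}
Let $\alpha>1$ be separated, let $d\in\{1,2\}$, and let $w$ be a weight on $\Z^L$ with $\sum_qw(q)\le\alpha^{dL}$. Put $\pi_1(Q)=Q(\alpha)$ and $\pi_2(Q)=(Q(\alpha),\alpha Q'(\alpha))$. Then
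$$
\sup_{v\in\R^d}\ \sum_{|\pi_d(Q)-v|\le1}w(Q)\le e^{o(n)}\qquad(n\to\infty),
$$
where $Q$ runs over the words of length $n$.
\end{theorem}

For $d=1$ and finitely supported $w$, this is a form of Shmerkin's theorem \cite{Sh} on the Frostman exponents of self-similar measures. The case $d=2$ is the new one.

\subsection{Difficulties when $\xi$ depends on $\alpha$}
\begin{itemize}
\item The pairs $(\xi,\alpha)$ whose orbit stays in a given arc form a null set in the plane, but we need to know the size of its projection. This calls for large deviation estimates with the right exponential rate.
\item The map $(\xi\alpha^n,\xi\alpha^{n+1})\mapsto(\xi\alpha^{n+1},\xi\alpha^{n+2})$ has a Jordan block as its derivative. The measures that arise are therefore not self-similar.
\item The indicator function of an arc does not have an absolutely convergent Fourier series. Smoothing each condition separately loses the exact constant in Theorem \ref{large}, so we smooth many conditions at once, as in a sieve.
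\end{itemize}

\subsection*{Remarks}
\begin{enumerate}
\item Our results leave open the formula $\omega(\alpha)=1/\alpha$ for typical $\alpha<\alpha_0$, and the existence of $Z_\alpha$-numbers for typical $\alpha$ between $1.58$ and $\pi^2/4$. They say nothing about the single base $3/2$, which is not separated.
\item The constant $\alpha_0$ is effective, but it is large and we have not optimised it.
\item The method of Peres and Schlag \cite{PS} gives $1-\omega(\alpha)\gg(\alpha-1)/|\log(\alpha-1)|$ for every $\alpha$ close to $1$. Thus the exponent $1/3$ in Theorem \ref{small} cannot be replaced by a number greater than $1$.
\end{enumerate}

\section{Preliminaries}\label{prelim}

\subsection{Notation}
We write $e(x)=e^{2\pi ix}$ and $H(t)=-t\log t-(1-t)\log(1-t)$, and $\Ball(v,r)$ is a closed Euclidean ball. For a continuous function $F$ on $\T^L$ let $\|F\|_A=\sum_{q\in\Z^L}|\widehat F(q)|$. This norm is submultiplicative and dominates the supremum norm. We fix a Schwartz function $\kappa\ge0$ on $\R$ which has integral $1$, is positive on $[-3,3]$, and has Fourier transform supported in $[-\frac12,\frac12]$.

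\subsection{Small values}
For a real polynomial $P$ of degree less than $A$ we have
\begin{equation}\label{remez}
\meas\Big\{y\in[-1,1]:|P(y)|<\delta\sup_{[-1,1]}|P|\Big\}\ll_A\delta^{1/A}\qquad(0<\delta<1);
\end{equation}
see \cite[Proposition 3.2]{KM}. We also need the standard analogue for holomorphic functions, with an explicit exponent.

\begin{lemma}\label{cartan}
Let $0<r_1<r_2<1$. There are $C,c>0$ with the following property. If $f$ is holomorphic on $|z|\le r_2$, $|f|\le K$ there, $K\ge2$ and $|f(0)|\ge1$, then for all $\delta>0$
$$\meas\{x\in[0,r_1]:|f(x)|\le\delta\}\le C\delta^{c/\log K}.$$
\end{lemma}

\begin{proof}
Fix $r_3\in(r_1,r_2)$. By Jensen's formula, $f$ has $m\le c^{-1}\log K$ zeros $z_i$ in $|z|\le r_3$. The function $g=f/\prod(z-z_i)$ has no zero in this disc, $|g(0)|\ge1$, and $|g|\le K(r_2-r_3)^{-m}$ by the maximum principle. Harnack's inequality gives $|g|\ge K^{-C'}$ on $[0,r_1]$. If $K^{C'}\delta\ge1$ the claim is trivial. Otherwise the set lies in $\{\prod|x-z_i|\le K^{C'}\delta\}$, which is empty for $m=0$ and has measure $\ll(K^{C'}\delta)^{1/m}\ll\delta^{c/\log K}$ for $m\ge1$, by Cartan's lemma.
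\end{proof}

\begin{definition}
A number $\alpha>1$ is separated if for every $K$ there is an $R$ such that $|Q(\alpha)|\ge R^{-N}$ for all $N\ge1$ and all nonzero $Q\in\Z[x]$ of degree less than $N$ with coefficients bounded by $K$.
\end{definition}

Almost every $\alpha$ is separated. Indeed, there are at most $(2K+1)^N$ such polynomials. Applying Lemma \ref{cartan} to $z^{\deg Q}Q(1/z)$, we see that for large $R$ the inequality fails on an exponentially small subset of any given compact interval in $(1,\infty)$. By the Borel--Cantelli lemma it holds almost everywhere for all large $N$. For transcendental $\alpha$, the remaining $N$ are covered by increasing $R$.

\subsection{Words and weights}
Let $L\ge1$. Throughout the paper $\beta=\alpha^L$. We call $q\in\Z^L$ a \emph{digit}, and identify it with the polynomial of degree less than $L$ having these coefficients. A \emph{word of length $n$} is a polynomial
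$$Q(x)=\sum_{j<n}q_j(x)x^{jL},\qquad q_j\in\Z^L.$$
A \emph{weight} is a function $w:\Z^L\to[0,1]$ with $w(0)=1$. Every function $w$ on digits is extended to words by $w(Q)=\prod_{j<n}w(q_j)$.

\subsection{Admissible lengths}
\begin{definition}
A number $\ell\in(0,1)$ is $\alpha$-admissible if, for some $L$, there is a continuous $F\ge0$ on $\T^L$ such that
$$F\ge1\text{ on }[0,\ell]^L,\qquad\int F\le\frac1{4\beta},\qquad\|F\|_A\le\frac\beta4.$$
\end{definition}

\section{Proofs of Theorems \ref{large}, \ref{Z} and \ref{small}}

The theorems follow from two criteria, which we deduce from Theorem \ref{count} in Sections \ref{secno} and \ref{secyes}.

\begin{proposition}\label{no}
For almost every $\alpha>1$, every $\alpha$-admissible $\ell$ satisfies $\omega(\alpha)\ge\ell$.
\end{proposition}

\begin{proposition}\label{yes}
Let $I$ be a closed arc, $J\subset(1,\infty)$ a compact interval and $\beta_0=(\min J)^L$. Suppose that there is a smooth $\Phi\ge0$ on $\T^L$, supported in $I^L$, such that
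$$\int\Phi=1,\qquad\int\Phi^2\le\frac{\beta_0}8,\qquad\|\Phi\|_A^2\le\frac{\beta_0^3}8.$$
Then, for almost every $\alpha\in J$, the arc $I$ contains an $\alpha$-orbit with $\xi>0$.
\end{proposition}

The test functions are supplied by the next two lemmas, which are proved in the appendix.

\begin{lemma}\label{brun}
There is an absolute constant $C_1\ge1$ with the following property. For $0<\ell\le1/2$, $I=[0,\ell]$ and $L\ge1$, there are smooth real functions $\Psi^\pm$ on $\T^L$ such that $\Psi^+=1$ on $I^L$, $\supp\Psi^-\subset I^L$, and
$$\|\Psi^\pm\|_A\le C_1^L,\qquad\|\Psi^\pm-1_{I^L}\|_p\le\tfrac12\ell^{L/p}\quad(p=2,4).$$
\end{lemma}

\begin{lemma}\label{selberg}
Let $0<\ell<1$, and let $f$ be a continuous real function on $\T$ with $\int f=0$ and $f=1$ on $[0,\ell]$. Suppose that $\|f\|_A\le a$, where $a>1$, and $\int f^2\le b$. If $t=\log\alpha/(2\log a)$ satisfies $t<1$ and $H(t)>t\log(a^2b)$, then some $\ell'>\ell$ is $\alpha$-admissible.
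\end{lemma}

\subsection{Proof of Theorem \ref{large} using Propositions \ref{no} and \ref{yes}}
Put $\alpha_0=2C_1^4$. Let $\alpha\ge\alpha_0$ and $\ell<1/\alpha$. The function $F=(\Psi^+)^2$ satisfies $\int F\le3\ell^L$ and $\|F\|_A\le C_1^{2L}\le2^{-L}\beta$. Taking $L$ large, we see that $\ell$ is $\alpha$-admissible. Hence $\omega(\alpha)\ge1/\alpha$ for almost every $\alpha\ge\alpha_0$.

Now let $I$ be a closed arc with rational endpoints and length $\ell\le1/2$, and let $J$ be a compact interval in $[\alpha_0,\infty)\cap(1/\ell,\infty)$. Let $\Phi$ be the translate of $(\Psi^-)^2/\int(\Psi^-)^2$ supported in $I^L$. Since $\int(\Psi^-)^2\ge\ell^L/4$, we have
$$\int\Phi^2\le81\ell^{-L},\qquad\|\Phi\|_A^2\le16C_1^{4L}\ell^{-2L}\le16\cdot2^{-L}\beta_0^3.$$
Thus Proposition \ref{yes} applies for large $L$. Countably many pairs $(I,J)$ suffice to complete the proof. \qed

\subsection{Proof of Theorem \ref{Z}}
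Let $g(\theta)=\pi\max(\sin2\pi\theta,0)$. Then $\widehat g(0)=1$, $|\widehat g(\pm1)|=\pi/4$, $|\widehat g(\pm2k)|=1/(4k^2-1)$ for $k\ge1$, and the other coefficients vanish. Hence
$$\|g\|_A=2+\frac\pi2,\qquad\int g^2=\frac{\pi^2}4.$$

For (i), apply Lemma \ref{selberg} to $f(\theta)=1-g(\theta+\frac12)$, with $\ell=\frac12$, $a=1+\pi/2$ and $b=\pi^2/4-1$. We have $\log(a^2b)<2.273$. If $\alpha\le1.58$ then $t<0.243$, and since $H(t)/t$ is decreasing,
$$H(t)/t>H(0.243)/0.243>2.28.$$
So some $\ell'>1/2$ is $\alpha$-admissible, and Proposition \ref{no} applies.

For (ii), let $J$ be a compact interval in $(\pi^2/4,\infty)$, and note that $(2+\pi/2)^2<13<(\pi^2/4)^3$. The function $g$ is a limit in the Sobolev space $H^1(\T)$, and hence in $\|\cdot\|_A$, of smooth functions $\varphi\ge0$ with integral $1$ and compact support in $(0,\frac12)$. Choose one with $\int\varphi^2<\min J$ and $\|\varphi\|_A^2<(\min J)^3$, and apply Proposition \ref{yes} to $\Phi=\varphi^{\otimes L}$ with $L$ large. \qed

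\subsection{Proof of Theorem \ref{small}}
We may assume that $\delta=2(\alpha-1)^{1/3}<1$. Let $g$ be the symmetric tent function of height $2/\delta$ on $[1-\delta,1]$. A translate of $g$ has nonnegative Fourier coefficients, so $\|g\|_A=2/\delta$. Apply Lemma \ref{selberg} to $f=1-g$, with $\ell=1-\delta$, $a=2/\delta$ and $b=4/(3\delta)$. Here $t<\alpha-1=\delta^3/8<1/(a^2b)$, and so $H(t)>t\log(1/t)>t\log(a^2b)$. Now use Proposition \ref{no}. \qed

\section{Notes on the proofs}

This section is for orientation only.

\subsection{Where double roots come from}
If $\xi$ is large and we perturb $\xi$ and $\alpha$ slightly, then $\xi\alpha^i$ changes by about $\alpha^i(x+iy)$, where $x$ and $y$ are suitably scaled coordinates. A character of $\T^{nL}$, regarded as a word $Q$, becomes a multiple of
$$e\big(xQ(\alpha)+y\alpha Q'(\alpha)\big).$$
It survives averaging over $x$ and $y$ only if $\alpha$ is an approximate double root of $Q$.

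We have to show that an event has probability less than $\beta^{-n}$. A majorant of such an event has Fourier coefficients whose absolute sum exceeds $\beta^n$ times its mean. The condition on $Q(\alpha)$ alone saves at most $\beta^n$, and so always falls short. The two conditions together save $\beta^{2n}$.

\subsection{The counting theorem}
We follow the scheme of Shmerkin \cite{Sh}, which builds on \cite{Ho}. If too many words land in one unit cell, then at a finer scale they separate, and they define a measure $\nu$ with exponentially small atoms. A contradiction follows once we know that convolution with $\nu$ reduces the relevant $\ell^p$ norm.

In the plane, the obstruction is a set that is nearly full along lines. As in the work of Corso and Shmerkin \cite{CS} on self-similar measures in $\R^d$, we exclude it by using information on projections, which here comes from the case $d=1$. In place of an inverse theorem we give a direct probabilistic argument, which tolerates the shear of the Jordan block. The link between porosity and the decay of $\ell^p$ norms under convolution appears on the line in \cite{RS}.

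\section{Arcs containing no orbit}\label{secno}

In this section we prove Proposition \ref{no}.

\begin{lemma}\label{area}
Let $\alpha$ be separated and let $\ell$ be $\alpha$-admissible, with $L$ as in the definition. For all large $n$, and any arcs $I_0,\dots,I_{nL-1}$ of length $\ell$, the set
$$\{(x,y)\in[-3,3]^2:\ \alpha^i(x+iy)\in I_i\ \text{ for }0\le i<nL\}$$
has area at most $(4/(5\beta))^n$.
\end{lemma}

\begin{proof}
Since $\|F\|_A\ge1$, we have $\beta\ge4$. The function $F_1=F+1/(2\beta)$ therefore satisfies $1/(2\beta)\le\int F_1\le3/(4\beta)$ and $\|F_1\|_A\le\beta/2$. Thus $w=|\widehat F_1|/\int F_1$ is a weight with sum at most $\beta^2$.

Majorise the indicator function of the set by a constant multiple of $\kappa(x)\kappa(y)$ times a product of $n$ translates of $F_1$, one for each block of $L$ consecutive indices. Expanding in Fourier series and integrating, we find that the area is
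$$\ll\Big(\int F_1\Big)^n\sum_{|\pi_2(Q)|\le1}w(Q).$$
The lemma follows from Theorem \ref{count}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{no}]
Fix a closed arc $I$ with rational endpoints, and a separated $\alpha$ for which some $\ell>|I|$ is admissible. We find a neighbourhood of $\alpha$ in which almost no base has an orbit in $I$ with $\xi>0$. This suffices, because there are countably many $I$, countably many such neighbourhoods cover the relevant $\alpha$, and negative $\xi$ correspond to the arc $-I$.

Put $\varsigma=(\ell-|I|)/6$, fix a large $n$ and let $N=nL$. Let
$$u_i(a,b)=b^ia^{1-i},\qquad\Theta(a,b)=(u_N(a,b),u_{N+1}(a,b)).$$
Let $\cZ$ be the set of $(a,b)$ such that $a\ge a_*$, $|b/a-\alpha|\le\iota$, and $u_i(a,b)\in I$ modulo one for all $i\ge0$. The map $\Theta$ preserves $b/a$ and sends $\cZ$ into itself. Choose $\iota$ so small and $a_*\ge1$ so large that $(\alpha-\iota)^L\ge6\beta/7$ and
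\begin{equation}\label{lin}
\big|u_i(a+x,\,b+\alpha(x+y))-u_i(a,b)-\alpha^i(x+iy)\big|\le\varsigma
\end{equation}
for all $(a,b)\in\cZ$, $|x|,|y|\le3$ and $i\le N+1$. This is possible because the gradient of $u_i$ is $((1-i)(b/a)^i,\,i(b/a)^{i-1})$.

Let $S$ be a unit square containing a point $(a,b)\in\cZ$. In the coordinates $(x,y)$ of \eqref{lin}, the square $S$ lies in $[-2,2]^2$. Take a maximal $\rho$-separated subset of $S\cap\cZ$ for the supremum norm in these coordinates, where $\rho=\varsigma\alpha^{-N-1}/(N+2)$. The squares of side $\rho$ centred at its points do not overlap. By \eqref{lin}, on each of them $u_i(a,b)+\alpha^i(x+iy)$ is within $2\varsigma$ of $I$ for all $i<N$. By Lemma \ref{area}, the number of points is at most
$$\rho^{-2}(4/(5\beta))^n\le(5\beta/6)^n,$$
provided $n$ was chosen large enough. Points of $S\cap\cZ$ at distance at most $\rho$ have values of $u_N$, and of $u_{N+1}$, that differ by at most $3\varsigma\le1/2$. Hence $\Theta(S\cap\cZ)$ is covered by $(5\beta/6)^n$ unit squares.

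By iteration, $\Theta^t(S\cap\cZ)$ is covered by $(5\beta/6)^{tn}$ unit squares. On this set $a\ge(6\beta/7)^{tn}$, so within each square the ratio $b/a$ varies by $O((6\beta/7)^{-tn})$. Letting $t\to\infty$, we conclude that the values of $b/a$ on $S\cap\cZ$, and hence on $\cZ$, form a null set. Finally, any orbit in $I$ with $\xi>0$ and base within $\iota$ of $\alpha$ has two consecutive terms that form a point of $\cZ$.
\end{proof}

\section{Arcs containing an orbit}\label{secyes}

In this section we prove Proposition \ref{yes}, by showing that a Riesz-type product in $\xi$ never loses all its mass. Put $w=|\widehat\Phi|$ and $\Lambda=\|\Phi\|_A$, and note that $\beta_0\ge8$. Let $K$ be large and put $\varepsilon=(\log K)^{-3}$. Let $\cQ_n$ be the set of words of length $n$ such that $q_{n-1}\ne0$ and $\|q_{n-1-s}\|_\infty\le K2^s$ for $0\le s<n$. Define
$$
E_n(\alpha)=\sum_{t\in\Z}\Bigg(\sum_{\substack{Q\in\cQ_n,\ |Q(\alpha)|\le e^{\varepsilon n}\\ |\alpha Q'(\alpha)-t|\le1}}w(Q)\Bigg)^2.
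$$

\begin{lemma}\label{energy}
If $K$ is large enough, then for almost every $\alpha\in J$ we have $E_n(\alpha)\le e^{-10\varepsilon n}$ for all large $n$.
\end{lemma}

\begin{proof}
Put $w_0=\Lambda/\beta_0^2<1$, $u=\min(1,w/w_0)$ and $v=\max(w^2,w_0w)$. These are weights, and
$$uv=w^2,\qquad\sum u\le\beta_0^2,\qquad\sum v\le\int\Phi^2+\Lambda^2/\beta_0^2\le\beta_0/4.$$
Let $\alpha$ be separated. By the Cauchy--Schwarz inequality and Theorem \ref{count}, applied to $u$ with $d=2$,
\begin{equation}\label{EV}
E_n(\alpha)\le e^{\varepsilon n+o(n)}\sum_{Q\in\cQ_n,\ |Q(\alpha)|\le e^{\varepsilon n}}v(Q).
\end{equation}

Put $\theta=(\log K)^{-2}$. Since $\sup_{q\ne0}v(q)<1$, there is a $\lambda\in(1,2]$, independent of $K$, such that multiplying $v$ by $\lambda$ on the nonzero digits again gives a weight. Its sum is at most $\beta_0$. By Theorem \ref{count} with $d=1$, the words with at least $\theta n$ nonzero digits contribute at most $\lambda^{-\theta n}e^{\varepsilon n+o(n)}$ to the sum in \eqref{EV}.

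The other words have total $v$-weight at most $e^{H(\theta)n}\beta_0^{\theta n}$. For $Q\in\cQ_n$, the coefficient of $z^i$ in $f(z)=z^{\deg Q}Q(1/z)$ is at most $2K2^{i/L}$ in absolute value. So $|f|\ll_LK$ on $|z|\le(\min J)^{-1/2}$. Moreover, $|Q(\alpha)|\le e^{\varepsilon n}$ implies $|f(1/\alpha)|\le e^{\varepsilon n}8^{1-n}\le8e^{-n}$. By Lemma \ref{cartan} this happens on a subset of $J$ of measure $\ll e^{-3c_1n/\log K}$, where $c_1>0$ is independent of $K$.

For large $K$ we have $H(\theta)+\theta\log\beta_0\le c_1/\log K$. By Markov's inequality and the Borel--Cantelli lemma, for almost every $\alpha$ these words contribute at most $e^{-c_1n/\log K}$ for all large $n$. Both $\theta\log\lambda$ and $c_1/\log K$ exceed $13\varepsilon$ for large $K$, and the lemma follows.
\end{proof}

Fix a smooth $\chi\ge0$ with integral $1$, supported in $[1,2]$, and a large integer $N_0$. Put
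$$\Phi_j(\xi,\alpha)=\Phi(\xi\alpha^{jL},\dots,\xi\alpha^{jL+L-1})\quad(j\ge N_0),\qquad\Phi_j=1\quad(0\le j<N_0),$$
and let
$$\mathsf M_N(\alpha)=\int\chi(\xi)\prod_{j<N}\Phi_j(\xi,\alpha)\,d\xi.$$
Given $N\ge N_0$, put $n=\lceil N/10\rceil$ and $m=N+1-n$. For $m\le j\le N$, define $\widetilde\Phi_j$ in the same way as $\Phi_j$, but with the Fourier series of $\Phi$ restricted to $\|q\|_\infty\le K2^{N-j}$. Let
$$h=\chi\prod_{j<m}\Phi_j,\qquad\Delta=(\widetilde\Phi_N-1)\prod_{m\le j<N}\widetilde\Phi_j,\qquad D_N(\alpha)=\int h\Delta\,d\xi.$$
Then
\begin{equation}\label{Delta}
\Delta(\xi,\alpha)=\sum_{Q\in\cQ_n}c_Q\,e\big(\xi\alpha^{mL}Q(\alpha)\big),\qquad|c_Q|\le w(Q).
\end{equation}

To compare $D_N$ with $\mathsf M_{N+1}-\mathsf M_N$, truncate the factors one at a time, starting with the index $N$. Each truncated factor is bounded by $\Lambda$. Since $\Phi$ is smooth, $|\Phi_{N-s}-\widetilde\Phi_{N-s}|\le C_2K^{-1}(4\Lambda)^{-s}$, where $C_2$ depends only on $\Phi$. Therefore
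\begin{equation}\label{tele}
|\mathsf M_{N+1}-\mathsf M_N-D_N|\le\frac{C_2}K\sum_{s<n}4^{-s}\,\mathsf M_{N-s}.
\end{equation}
We now fix $K$ so large that Lemma \ref{energy} holds and $2C_2/K\le\varepsilon/40$. Let $G(n_1)$ be the set of $\alpha\in J$ such that $E_n(\alpha)\le e^{-10\varepsilon n}$ for all $n\ge n_1$.

\begin{lemma}\label{incr}
There is a $c>0$ such that, for $N\ge N_0\ge10n_1$, the inequality
\begin{equation}\label{DN}
|D_N(\alpha)|\le e^{-2\varepsilon n}(\mathsf M_m(\alpha)+1)
\end{equation}
holds on $G(n_1)$ outside a set of measure $O(e^{-cN})$. The constants do not depend on $N_0$.
\end{lemma}

\begin{proof}
Fix $\alpha\in G(n_1)$. Put $\rho=\beta^{-m}e^{-\varepsilon n}$ and $\alpha_y=\alpha(1+\rho y)$ for $|y|\le1$, and let
$$\overline{\mathsf M}=\int_{-1}^1(\mathsf M_m(\alpha_y)+1)\,dy.$$

We first approximate $h$ by polynomials. Since $\Phi\le\Lambda\le\beta^{3/2}$, the derivatives of order $A$ of $(x,y)\mapsto h(\xi+\rho x,\alpha_y)$ are $\ll_AN^{2A}e^{-A\varepsilon n}\beta^{3N/2}$. For a sufficiently large fixed $A$, Taylor's theorem gives
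\begin{equation}\label{taylor}
h(\xi+\rho x,\alpha_y)=\sum_{a+b<A}h_{ab}(\xi)x^ay^b+O\big((1+|x|)^A\beta^{-N}\big).
\end{equation}
The $h_{ab}$ vanish outside $[1,2]$, and the error vanishes unless $\xi$ is within $|x|$ of $[1,2]$. All norms on the polynomials of degree less than $A$ are equivalent, and $h\ge0$. Hence $|h_{ab}(\xi)|$ is at most a constant times the integral of the left side of \eqref{taylor} over $[-1,1]^2$, plus $O(\beta^{-N})$. It follows that $\int|h_{ab}|\,d\xi\ll\overline{\mathsf M}$.

In the definition of $D_N$, replace $\xi$ by $\xi+\rho x$ and average against $\kappa(x)$. As $|\Delta|\le\Lambda^n\le\beta^{3n/2}$, we get
\begin{equation}\label{expand}
D_N(\alpha_y)=\sum_{a+b<A}y^b\int h_{ab}(\xi)\,U_a(\xi,y)\,d\xi+O(\beta^{-N/2}),
\end{equation}
where $U_a(\xi,y)=\int x^a\kappa(x)\Delta(\xi+\rho x,\alpha_y)\,dx$.

Next we estimate $U_a$ for fixed $\xi\in[1,2]$. At the point $(\xi+\rho x,\alpha_y)$, the phase in \eqref{Delta} equals
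$$\xi\alpha^{mL}Q(\alpha)+e^{-\varepsilon n}Q(\alpha)x+\lambda_Qy+O\big((1+|x|)N^2\beta^{N-2m}\big),$$
where $\lambda_Q=\xi e^{-\varepsilon n}(mLQ(\alpha)+\alpha Q'(\alpha))$. We have $N^2\beta^{N-2m}\Lambda^n\ll\beta^{-N/2}$, and the Fourier transform of $x^a\kappa(x)$ is supported in $[-\frac12,\frac12]$. Therefore
$$U_a(\xi,y)=\sum_{Q\in\cQ_n,\ |Q(\alpha)|\le e^{\varepsilon n}}c'_Q\,e(\lambda_Qy)+O(\beta^{-N/2}),\qquad|c'_Q|\ll w(Q).$$
Integrate the square of the modulus of this sum against $\kappa(y)$. Only pairs $Q,\widetilde Q$ with $|\lambda_Q-\lambda_{\widetilde Q}|\le1$ contribute, and for these $|\alpha Q'(\alpha)-\alpha\widetilde Q'(\alpha)|\ll Ne^{\varepsilon n}$. Hence
$$\int_{-1}^1|U_a(\xi,y)|^2dy\ll Ne^{\varepsilon n}E_n(\alpha)+\beta^{-N}\ll e^{-8\varepsilon n}.$$
By \eqref{expand}, $\int_{-1}^1|D_N(\alpha_y)|\,dy\ll e^{-4\varepsilon n}\overline{\mathsf M}$. So $|D_N(\alpha_y)|\le e^{-3\varepsilon n}\overline{\mathsf M}$ outside a set of $y$ of measure $O(e^{-\varepsilon n})$.

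By \eqref{taylor} with $x=0$, the function $\mathsf M_m(\alpha_y)+1$ differs by $O(\beta^{-N})$ from a polynomial in $y$ of degree less than $A$. By \eqref{remez}, it is at least $e^{-\varepsilon n}\overline{\mathsf M}$ outside a set of measure $O(e^{-\varepsilon n/A})$. Thus \eqref{DN} fails on a proportion $O(e^{-\varepsilon n/A})$ of the interval $[\alpha_{-1},\alpha_1]$. Every point of $G(n_1)$ is the centre of such an interval, and a subfamily of bounded overlap covers $G(n_1)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{yes}]
By Lemma \ref{incr}, for all $\alpha\in G(n_1)$ outside a set of measure $O(e^{-cN_0})$, the inequality \eqref{DN} holds for every $N\ge N_0$. Fix such an $\alpha$ and put $\eta=\varepsilon/20$. We show by induction that $\mathsf M_{N+1}\ge(1-\eta)\mathsf M_N$. This is clear for $N<N_0$, where both masses equal $1$.

Let $N\ge N_0$. The inductive hypothesis gives $\mathsf M_{N-s}\le2^s\mathsf M_N$ and $\mathsf M_m+1\le2e^{2\eta N}\mathsf M_N$. By \eqref{tele} and \eqref{DN},
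$$|\mathsf M_{N+1}-\mathsf M_N|\le\Big(\frac{2C_2}K+2e^{-\varepsilon N/10}\Big)\mathsf M_N\le\eta\,\mathsf M_N,$$
provided $N_0$ is large. This completes the induction.

In particular $\mathsf M_N(\alpha)>0$ for every $N$. By compactness there is a $\xi\in[1,2]$ with $\xi\alpha^i\in I$ for all $i\ge N_0L$, so $I$ contains an $\alpha$-orbit. Now let $N_0\to\infty$, then let $n_1\to\infty$, and use Lemma \ref{energy}.
\end{proof}

\section{Strips and convolutions}

It remains to prove Theorem \ref{count}. Let $\mu_n=\sum_Qw(Q)\delta_{\pi_d(Q)}$, the sum being over the words of length $n$. The main case is the following, in which we do not assume that $w(0)=1$.

\begin{proposition}\label{finite}
Let $\alpha$ be separated, and let $w:\Z^L\to[0,1]$ be finitely supported with $\sum w\le\beta^d$. Then $\sup_v\mu_n(\Ball(v,1))\le e^{o(n)}$.
\end{proposition}

We prove this first for $d=1$ and then for $d=2$, by the same argument. The first case enters the second only through Lemma \ref{strip}.

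\subsection{Notation}
Let $w$ be as in Proposition \ref{finite}. We only consider words with digits in its support. Put $M=\beta$ if $d=1$, and $M=\beta\left(\begin{smallmatrix}1&0\\L&1\end{smallmatrix}\right)$ if $d=2$. Then $\pi_d(x^LQ)=M\pi_d(Q)$, and hence
\begin{equation}\label{self}
\mu_{a+b}=\mu_a*M^a\mu_b,\qquad\|M^{\pm n}\|\le(1+nL)\beta^{\pm n},
\end{equation}
where $M^a\mu_b$ denotes the pushforward. We can therefore fix $r\ge4$ such that $\supp\mu_n\subset M^n\Ball(0,r/4)$ for all $n$.

\begin{lemma}\label{strip}
Suppose that $d=1$, or that $d=2$ and Proposition \ref{finite} holds for $d=1$. Then the $1$-neighbourhood of a line in $\R^d$ has $\mu_n$-mass at most $\beta^ne^{o(n)}$, uniformly in the line.
\end{lemma}

\begin{proof}
For $d=1$ the total mass is at most $\beta^n$. Let $d=2$. Applying the case $d=1$ to $w/\beta$, we see that the words $P$ of length $k$ with $P(\alpha)$ in a given interval of bounded length have total weight at most $\beta^ke^{o(k)}$.

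Write the neighbourhood as $|\lambda(Q)-t|\le1$, where $\lambda(Q)=aQ(\alpha)+b\alpha Q'(\alpha)$ and $a^2+b^2=1$. Then
$$\lambda(x^{jL}P)=\beta^j\big((a+bjL)P(\alpha)+b\alpha P'(\alpha)\big).$$
The numbers $c_j=|a+bjL|+|b|$ satisfy $c_0\ge1$ and $c_i\le(1+L|i-j|)c_j$. So the digits of index less than $j$ contribute $O(\beta^jc_j)$ to $\lambda(Q)$, and also $1\ll\beta^jc_j$.

Fix $k$, and let $Y=1+\max|\alpha P'(\alpha)|$, the maximum being over the words of length $k$. Split the digits of $Q$ into consecutive groups of $k$, and choose the groups from the highest to the lowest. Suppose that a full group $P$ begins at an index $j$ with $|a+bjL|\ge Y|b|$. Then $c_j\le2|a+bjL|$ and $|b\alpha P'(\alpha)|\le|a+bjL|$. Hence the higher groups confine $P(\alpha)$ to an interval whose length is bounded independently of $k$.

There are at most $2Y+2$ other groups, each of total weight at most $\beta^{2k}$. The mass is therefore $\ll_k(\beta^ke^{o(k)})^{n/k}$, and $k$ is arbitrary.
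\end{proof}

\subsection{A flattening lemma}
Let $k$ be large, and put $T=M^k$ and $B=\beta^k$. In exponents of $B$, the symbol $o(1)$ refers to $k\to\infty$. Thus $\|T^{\pm1}\|=B^{\pm1+o(1)}$, and we assume that $\|T^{-1}\|\le1/4$.

For each $z\in\Z^d$ fix a lattice point nearest to $T^{-1}z$, and call it the \emph{parent} of $z$. Put $z^{(0)}=z$, and let $z^{(j+1)}$ be the parent of $z^{(j)}$. We regard $z^{(j)}$ as a node of level $j$. Each node has at most $B^3$ children, and
\begin{equation}\label{anc}
|z^{(j)}-T^{-j}z|\le2.
\end{equation}

\begin{lemma}\label{flat}
Let $\gamma,\sigma\in(0,1]$ and $\eta=\sigma/28$. If $k$ is large enough, there is a $c>0$ such that the following holds for all large $h$. Let $\cH_0,\dots,\cH_{h-1}\subset\Z^d$, and suppose that for each $j$ and each line segment $\Sigma$ of length $|\Sigma|\ge B$,
\begin{equation}\label{porous}
\#\{z\in\cH_j:\operatorname{dist}(z,\Sigma)\le5\}\le|\Sigma|B^{-2\gamma/3}.
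\end{equation}
Let $\cA$ be the set of $z\in\Z^d$ such that $z^{(j)}\notin\cH_j$ for at most $\eta h$ values of $j<h$. Let $\nu$ be a probability measure on $\Z^d\cap T^h\Ball(0,2)$ whose atoms have mass at most $B^{-\sigma h}$. Then, for $p\ge2$ and every finitely supported $g$ that vanishes outside $\cA$,
$$\|\nu*g\|_p\le e^{-ch/p}\|g\|_p.$$
\end{lemma}

\begin{proof}
Put $\sigma'=\sigma/7$ and $K=\lceil B^{27}\rceil$. We will show that
\begin{equation}\label{miss}
\nu^{*K}(\cA+y)\le(K+1)2^{-h}\qquad\text{for all }y\in\Z^d.
\end{equation}
This implies the lemma. Indeed, let $\check\nu$ be the reflection of $\nu$, and suppose that $\|g\|_2=1$. The symmetric measure $\nu^{*K}*\check\nu^{*K}$ also satisfies \eqref{miss}. By Jensen's inequality and Schur's test,
$$\|\nu*g\|_2^{2K}\le\int_{\T^d}|\widehat\nu|^{2K}|\widehat g|^2=\langle\nu^{*K}*\check\nu^{*K}*g,g\rangle\le(K+1)2^{-h}.$$
This is the case $p=2$, and interpolation with $p=\infty$ gives the rest.

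Let $X$ have law $\nu$. Call a node $z$ of level $j\in[1,h]$ \emph{spread} if, conditionally on $X^{(j)}=z$, every ball of radius $10$ contains $X^{(j-1)}$ with probability at most $1-1/B$.

\medskip
\textbf{Claim 1:} With probability at least $1-2^{-h}$, at least $\sigma'h$ of the nodes $X^{(j)}$ are spread.

For each node that is not spread, fix a ball witnessing this, and call the step to a child outside that ball \emph{exceptional}. The probability of at least $\sigma'h$ exceptional steps is at most $2^hB^{-\sigma'h}$. There are $O(1)$ choices for $X^{(h)}$, and $O(1)$ choices for each unexceptional step from a node that is not spread. So at most $C^hB^{6\sigma'h}$ values of $X$ have fewer than $\sigma'h$ exceptional steps and fewer than $\sigma'h$ spread nodes, where $C$ is absolute. Their total mass is at most $C^hB^{-\sigma'h}$. The claim follows, since $B$ is large.

\medskip
Now let $X_1,\dots,X_K$ be independent with law $\nu$, and let $\cF_j$ be the $\sigma$-algebra generated by $X_1^{(j)},\dots,X_K^{(j)}$. Call the level $j$ \emph{good} if at least $\sigma'K/2$ of these nodes are spread. Put $V_j=T^{-j}(X_1+\dots+X_K-y)$.

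\medskip
\textbf{Claim 2:} If $j<h$ is good, then $\Prob(\operatorname{dist}(V_j,\cH_j)\le4\mid\cF_j)\le B^{-\gamma/2}$.

Given $\cF_j$, the $X_i$ are independent. We generate $X_i$ by taking two independent samples from its conditional law and selecting one of them with a fair bit $\epsilon_i\in\{0,1\}$. Then $V_j=v+\sum_i\epsilon_iv_i$, where $v$ and the $v_i$ depend only on the samples, and $|v_i|\le4$ by \eqref{anc}.

If $X_i^{(j)}$ is spread, then with probability at least $1/B$ the ancestors of level $j-1$ of the two samples are more than $10$ apart. In that case $|v_i|\ge6/\|T\|\ge B^{-2}$. By Chebyshev's inequality, at least $B^{25}$ of the $v_i$ have length at least $B^{-2}$, except with probability $O(B^{-25})$. Since $d\le2$, the pigeonhole principle then gives $\lfloor B^8\rfloor$ of them within $B^{-8}$ of a single vector $v_*$, where $B^{-2}\le|v_*|\le4$. Condition on everything except the corresponding bits. Then $V_j$ is within distance $1$ of $v'+Sv_*$, where $v'$ is fixed and $S$ is binomial with parameters $\lfloor B^8\rfloor$ and $\frac12$.

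A given point is within distance $5$ of $v'+tv_*$ for $O(1/|v_*|)$ integers $t$. By \eqref{porous}, the integers $t$ with $\operatorname{dist}(v'+tv_*,\cH_j)\le5$ therefore form a proportion $O(B^{-2\gamma/3})$ of any interval of length $B^3$. The law of $S$ is unimodal, with atoms of mass $O(B^{-4})$. So it gives these integers mass $O(B^{-2\gamma/3})$, which proves the claim.

\medskip
Put $s=30$. For $s\le j<h$ let $V'_j=\sum_iT^{-s}X_i^{(j-s)}-T^{-j}y$. By \eqref{anc},
$$|V_j-V'_j|\le2K\|T^{-1}\|^s\le1.$$
Let $\mathcal E_j$ be the event that $j$ is good and $\operatorname{dist}(V'_j,\cH_j)\le3$. Then $\mathcal E_j\in\cF_{j-s}$, and $\Prob(\mathcal E_j\mid\cF_j)\le B^{-\gamma/2}$ by Claim 2. Hence any $t$ of these events whose indices are congruent modulo $s$ occur together with probability at most $B^{-\gamma t/2}$.

Suppose that every $X_i$ satisfies the conclusion of Claim 1, and that $\sum_iX_i-y\in\cA$. Then at least $\sigma'h/2$ levels are good. By \eqref{anc}, $\operatorname{dist}(V_j,\cH_j)\le2$ for all but $\sigma'h/4$ levels $j<h$. So at least $\sigma'h/4-s$ of the events $\mathcal E_j$ occur, and at least $\sigma'h/(5s)$ of these have congruent indices. The probability of this is at most $2^hB^{-\gamma\sigma'h/(10s)}\le2^{-h}$. Together with Claim 1, this proves \eqref{miss}.
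\end{proof}

\section{Completing the proof of Theorem \ref{count}}

\begin{proof}[Proof of Proposition \ref{finite}]
Fix $p\ge2$, and put
$$S(n)=\sum_{z\in\Z^d}\mu_n(\Ball(z,r))^p,\qquad\tau=\limsup_{n\to\infty}\frac{\log S(n)}{n\log\beta}.$$
Translating the lattice, or replacing $r$ by another fixed radius that is at least $1$, changes such a sum by a bounded factor. We show that $\tau\le d$. This gives $\sup_v\mu_n(\Ball(v,1))\le\beta^{dn/p}e^{o(n)}$, and the proposition follows on letting $p\to\infty$.

Suppose that $\tau>d$. Since $\tau\le dp$, we can write $\tau=d+2\gamma(p-1)$ with $0<\gamma\le1$. As $\alpha$ is separated, there is an $R>1$ such that the values at $\alpha$ of distinct words of any length $n'$ differ by at least $R^{-n'}$. Choose $\theta\in(0,1]$ with $R^\theta<\beta$, and put $\sigma=\gamma\theta/2$ and $\eta=\sigma/28$. Then take $k$ large, and let $n=kh$.

\medskip
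\textbf{Step 1: heavy nodes.} For $0\le j\le h$ and $z\in\Z^d$, let $W_j(z)=\mu_{n-jk}(\Ball(z,r))$. In particular $\|W_0\|_p^p=S(n)$, and $W_h$ is the indicator function of $\Ball(0,r)$. Let $j<h$, and let $z'$ be the parent of $z$. By \eqref{self},
$$W_j(z)=\int\mu_k(\Ball(z-Tu,r))\,d\mu_{n-(j+1)k}(u).$$
The integrand vanishes unless $|T^{-1}z-u|\le r/2$, and in that case $u\in\Ball(z',r)$. So $W_j(z)=\rho_j(z)W_{j+1}(z')$, where $\rho_j(z)$ is the average of $\mu_k(\Ball(z-Tu,r))$ with respect to a probability measure in $u$ that depends only on $j$ and $z'$. We put $\rho_j(z)=0$ if $W_{j+1}(z')=0$.

Let $\cH_j=\{z:\rho_j(z)>B^\gamma\}$. Summing over the children of any one node, we have $\sum\rho_j(z)\ll B^d$. By Jensen's inequality and the definition of $\cH_j$ we also have
\begin{equation}\label{children}
\sum\rho_j(z)^p\ll S(k)\le B^{\tau+o(1)},\qquad\sum_{z\notin\cH_j}\rho_j(z)^p\ll B^{d+\gamma(p-1)}=B^{\tau-\gamma(p-1)}.
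\end{equation}

By Lemma \ref{strip}, the sum of $\rho_j$ over the children of one node that lie within distance $5$ of a given line is at most $B^{1+o(1)}$. Thus at most $B^{1-\gamma+o(1)}$ of them belong to $\cH_j$. The lattice points within distance $5$ of a segment of length $B$ have $B^{o(1)}$ distinct parents. Hence \eqref{porous} holds for large $k$.

Let $\cA$ be as in Lemma \ref{flat}. We sum over the possible sets $\{j:z^{(j)}\notin\cH_j\}$ and apply \eqref{children} at each level. This gives
$$\sum_{z\notin\cA}W_0(z)^p\ll2^hB^{(\tau-\gamma(p-1)\eta+o(1))h}.$$
Now fix $k$ large, and apply Lemma \ref{flat} to $g=W_01_{\cA}$. We conclude that there is a $c'>0$ such that
\begin{equation}\label{gain}
\|\nu*W_0\|_p^p\le\beta^{(\tau-c')n}
\end{equation}
for all large $h$ and all $\nu$ as in that lemma.

\medskip
\textbf{Step 2: passing to a finer scale.} Write a large integer $N$ as $n+n'$, where $n=kh$ and $n'=\theta n+O(k)$. Partition $\R^d$ into unit cubes $D$, and put $a_D=\mu_{n'}(D)$. By \eqref{self},
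$$\mu_N=\sum_D\mu_n*M^n(\mu_{n'}|_D).$$
The term corresponding to $D$ is supported in $M^n(D+\Ball(0,r/4))$, and a ball of radius $r$ meets $O(1)$ of these sets. For $a_D>0$, let $\nu_D$ be obtained from $a_D^{-1}M^n(\mu_{n'}|_D)$ by moving each atom to a nearest lattice point. Then
\begin{equation}\label{split}
S(N)\ll\sum_Da_D^p\,\|\nu_D*W_0\|_p^p.
\end{equation}

The total mass of $\mu_{n'}$ is at most $\beta^{dn'}$. So the cubes with $a_D\le\beta^{\gamma n'}$ contribute at most $\beta^{(\tau-\gamma(p-1))n'}S(n)$ to the sum in \eqref{split}.

Suppose that $a_D>\beta^{\gamma n'}$. Distinct words give distinct atoms of $\nu_D$, because $M^n$ multiplies the first coordinate by $\beta^n$ and $\beta^nR^{-n'}\to\infty$. Since $w\le1$, each atom has mass at most $\beta^{-\gamma n'}\le B^{-\sigma h}$. After translation by a lattice vector, $\nu_D$ is supported in $T^h\Ball(0,2)$, so \eqref{gain} applies. These cubes therefore contribute $\ll S(n')\beta^{(\tau-c')n}$.

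Both $n$ and $n'$ are comparable to $N$. It follows that $S(N)\le\beta^{(\tau-c'')N}$ for some $c''>0$ and all large $N$. This contradicts the definition of $\tau$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{count}]
Given $\delta>0$, choose a finite set of digits which contains $0$ and whose complement has total weight at most $\delta$. Let $\mu'_n$ be the measure associated with the restriction of $w$ to this set.

First specify the positions and the values of the digits that lie outside the finite set. The total weight of these choices is at most $(1+\delta)^n$. For each choice, the remaining digits produce a translate of a measure that is dominated by $\mu'_n$, because $w(0)=1$. Hence
$$\sup_v\mu_n(\Ball(v,1))\le(1+\delta)^n\sup_v\mu'_n(\Ball(v,1))\le(1+\delta)^ne^{o(n)}$$
by Proposition \ref{finite}. Since $\delta$ is arbitrary, the theorem follows.
\end{proof}

\section{Appendix}

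Here we construct the test functions. The first construction imitates the truncation in Brun's sieve, with the error estimated by Rankin's trick. The second uses a square, as in Selberg's sieve.

\begin{proof}[Proof of Lemma \ref{brun}]
Fix a smooth nondecreasing function $\phi$ on $\R$ which equals $0$ on $(-\infty,0]$ and $1$ on $[1,\infty)$. For $k\ge0$ put $\rho_k=2^{-k-1}\ell$ and
$$\psi_k^+(\theta)=\phi\Big(\frac\theta{\rho_k}+1\Big)-\phi\Big(\frac{\theta-\ell}{\rho_k}\Big),\qquad\psi_k^-(\theta)=\phi\Big(\frac\theta{\rho_k}\Big)-\phi\Big(\frac{\theta-\ell}{\rho_k}+1\Big).$$
These functions are supported in an interval of length at most $1$, and we regard them as functions on $\T$. We have $\psi_k^+=1$ on $I$ and $\supp\psi_k^-\subset I$. Fix a sign, and put $f_0=\psi_0^\pm$ and $f_k=\psi_k^\pm-\psi_{k-1}^\pm$ for $k\ge1$.

Each $f_k$ is a sum of at most two functions of the form $\varphi((\theta-\theta_0)/\rho_k)$, with $\varphi$ taken from a fixed finite list in $C_c^\infty(\R)$. Since $\sum_{q\in\Z}\rho|\widehat\varphi(\rho q)|\ll1$ for $0<\rho\le1$, we have $\|f_k\|_A\le C_0$ for an absolute constant $C_0\ge1$. Moreover $|f_k|\le1$, and $f_k$ vanishes outside a set of measure $2^{1-k}\ell$. Hence $\|f_k\|_p\le2\ell^{1/p}2^{-k/4}$ for $p=2,4$, and $1_I=\sum_kf_k$ in $L^p$. Define
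$$\Psi^\pm(\theta_1,\dots,\theta_L)=\sum_{k_1+\dots+k_L\le48L}f_{k_1}(\theta_1)\cdots f_{k_L}(\theta_L).$$
For the upper sign, the $f_k$ with $k\ge1$ vanish on $I$, so $\Psi^+=1$ on $I^L$. For the lower sign, every term is supported in $I^L$.

There are $\binom{49L}L\le(49e)^L$ terms, so we may take $C_1=49eC_0$. Finally, the omitted terms give
$$\|\Psi^\pm-1_{I^L}\|_p\le2^{-6L}\Big(\sum_{k\ge0}2^{k/8}\|f_k\|_p\Big)^L\le\Big(\frac{25}{64}\Big)^L\ell^{L/p}.\qedhere$$
\end{proof}

\begin{proof}[Proof of Lemma \ref{selberg}]
By hypothesis, $\log\alpha=2t\log a<H(t)-t\log b$. So for some $t'$ slightly less than $t$,
$$2t'\log a<\log\alpha<H(t')-t'\log b.$$
Let $k=\lfloor t'L\rfloor$ and
$$F(\theta_1,\dots,\theta_L)=2\binom Lk^{-2}\Bigg(\sum_{\substack{S\subset\{1,\dots,L\}\\ \#S=k}}\ \prod_{i\in S}f(\theta_i)\Bigg)^2.$$
Since $\int f=0$, the products are pairwise orthogonal. Hence
$$\int F\le2b^k\binom Lk^{-1}=e^{-(H(t')-t'\log b+o(1))L},\qquad\|F\|_A\le2a^{2k}.$$
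For large $L$, these quantities are at most $1/(4\beta)$ and $\beta/4$ respectively. Finally, $F$ is continuous and equals $2$ on $[0,\ell]^L$, so $F\ge1$ on $[0,\ell']^L$ for some $\ell'>\ell$.
\end{proof}

\end{document}
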